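\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pal}{\partial}
\newcommand{\ch}{\hat{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Hypersurface singularities and their $G$-function]
{Isolated Hypersurface Singularities: closed formulae for their $G$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
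A primitive form makes the unfolding space of an isolated hypersurface singularity into a Frobenius manifold, whose genus one potential is the $G$-function. Closed formulae for this function have been available for the simple and the simple elliptic singularities. Here they are obtained for every isolated hypersurface singularity and every primitive form. The differential $dG$ is expressed through residues, and $G$ itself through a limit of block Toeplitz determinants of oscillatory integrals. For a weighted homogeneous singularity, on the space of relevant and marginal deformations, $e^G$ is a finite product of powers of explicit determinants. As an application, $G$ is shown to be constant if and only if the singularity is simple.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the work of K.~Saito \cite{KSa} and M.~Saito \cite{MSa}, the base of the universal unfolding of an isolated hypersurface singularity is a generically semisimple Frobenius manifold. The structure depends on the choice of a primitive form. Its genus one potential is the $G$-function of Dubrovin and Zhang \cite{DZ1} and Givental \cite{Gi1}, which also fixes the first dispersive correction to the associated integrable hierarchy. The definition of $G$ involves an isomonodromic $\tau$-function, written in canonical coordinates, and so does not readily produce a formula.

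Givental \cite{Gi1} found that $G=0$ for the simple singularities, and Hertling \cite{He1} proved that $G$ always extends holomorphically over the caustic. Strachan \cite{St} calculated $G$ for the simple elliptic singularities $\widetilde E_6,\widetilde E_7,\widetilde E_8$. These three cases have since been identified with the Gromov--Witten theory of elliptic orbifolds, and their modular properties are understood in all genera (see \cite{ST,MRS}). For superpotentials in one variable there are the formulae of Kokotov, Korotkin and Strachan \cite{KK,KS}. For invertible polynomials the mirror theorem of \cite{HLSW} interprets the Taylor coefficients of $G$ as FJRW invariants. A closed formula for a general singularity does not seem to have been given.

The aim of this paper is to supply one, with no restriction on the singularity, the primitive form or the direction of deformation. Theorem \ref{residue} gives $dG$ by a residue formula which remains valid on the caustic. Theorem \ref{toeplitz}, the main result, gives $G$ to order $N$ in terms of one $N\times N$ block Toeplitz matrix. Theorem \ref{weighted} gives a finite formula for all weighted homogeneous singularities along their relevant and marginal deformations. For $\widetilde E_{6,7,8}$ these deformations fill the whole base, so the cases treated in \cite{St} are included. Finally, Corollary \ref{converse} is the converse of Givental's vanishing theorem.

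Several ingredients are taken from earlier work. The expression of $\tau_I$ through stationary phase is Givental's \cite{Gi1,Gi2}. The trivialization of the Brieskorn lattice by an exponential is that of Li, Li and Saito \cite{LLS}. The link between $\tau$-functions and block Toeplitz determinants rests on Widom's work \cite{W} and is developed in \cite{CW,CGL}. The use of the $E\circ E$ constraint to find marginal derivatives of $G$ comes from \cite{St}. Theorem \ref{weighted} has the shape of the genus one formula for Calabi--Yau manifolds \cite{BCOV,EFM}. Tang and Yan \cite{TY} have recently compared the BCOV invariant of a Calabi--Yau hypersurface with an analytic torsion of the corresponding Landau--Ginzburg orbifold; that invariant is real-valued and differs from the function studied here.

\section{The $G$-function}

Let $M$ be a generically semisimple Frobenius manifold of dimension $\mu$ and charge $\ch$, with unit $e$, Euler field $E$ and flat coordinates $t^\alpha$. Write $C_v$ for multiplication by $v$, and put $\VV=1-\frac{\ch}{2}-\nabla E$. Choose canonical coordinates with $E=\sum u_i\pal_{u_i}$, and set
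\[
\eta_i=\langle\pal_{u_i},\pal_{u_i}\rangle,\qquad
\Psi_{i\alpha}=\eta_i^{1/2}\frac{\pal u_i}{\pal t^\alpha},\qquad V=\Psi\VV\Psi^{-1}.
\]
The matrix $V$ is antisymmetric. Up to an additive constant \cite{DZ1},
\begin{equation}\label{Gdef}
G=\log\tau_I-\frac1{48}\sum_i\log\eta_i\,,\qquad
d\log\tau_I=\frac12\sum_{i\neq j}\frac{V_{ij}^2}{u_i-u_j}\,du_i\,.
\end{equation}
Additive constants in $G$ will be ignored. Two of the Virasoro constraints will be needed.

\begin{theorem}\label{virasoro}\cite{DZ1,DZ2}
The $G$-function satisfies
\[
dG(E)=\frac{\mu\ch}{48}-\frac14\tr\VV^2,\qquad
dG(E\circ E)=-\frac12\tr(\VV^2C_E)-\frac1{24}\tr C_{(\VV-\ch/2)E}\,.
\]
\end{theorem}

\section{Hypersurface singularities}

Let $F(x,s)$ be a holomorphic family of functions on a ball in $\C^n$. Assume that the critical scheme is finite over the parameter space and that the generic member has only Morse critical points. Subscripts $a,b,c,d$ on a function denote $x$-derivatives. The Jacobi ring and the formal Brieskorn lattice are
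\[
\RR=\mathcal O/(F_1,\dots,F_n),\qquad
\HH=\mathcal O[[z]]\Big/\sum_a(F_a+z\pal_a)\,\mathcal O[[z]],
\]
where $\psi$ stands for the form $\psi\,d^nx$. The lattice is locally free over functions of $s$ and $z$, and $\HH/z\HH=\RR$. Reduction to $\RR$ is denoted by a bar. Both $\RR$ and $\HH$ are direct sums over the critical points. The Gauss--Manin connection is
\[
\nabla_v=v+z^{-1}v(F),\qquad \nabla_{z\pal_z}=z\pal_z-z^{-1}F-\tfrac n2\,.
\]
For a function $\psi$, let $C_\psi$ be multiplication by $\psi$ on $\RR$, and put $\Nm\psi=\det C_\psi$.

Suppose that $F$ is a universal unfolding, with base $M$, of a germ $f$ of Milnor number $\mu$. The following properties of a primitive form $\zeta\in\HH$ will be used \cite{KSa,MSa,He2}. Its leading term $\phi=\bar\zeta$ is a unit. The map $v\mapsto v(F)$ identifies $TM$ with $\RR$ as an algebra, $E$ corresponds to $F$, and the metric is the Grothendieck residue $\Res[\phi^2v(F)v'(F)]$. The elements $\omega_\alpha=z\nabla_{\pal/\pal t^\alpha}\zeta$ form a basis $\omega$ of $\HH$, written as a row, with $\omega_1=\zeta$ and
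\begin{equation}\label{flat}
z\nabla_v\,\omega=\omega\,C_v\,,\qquad \nabla_{z\pal_z}\omega=\omega\,(\VV-z^{-1}C_E)\,.
\end{equation}

Return to a general family. At a Morse point $p_i$, with critical value $u_i$ and Hessian determinant $\Delta_i$, let $F^{ab}$ be the inverse Hessian matrix. Use it to raise indices, with summation over repeated indices, and put
\[
\ell_a=F^{bc}F_{abc}\,,\qquad Q=F^{ab}F^{cd}F_{abcd}\,,\qquad \Theta=F^{abc}F_{abc}\,.
\]
The stationary phase expansion of $(-2\pi z)^{-n/2}\int e^{(F-u_i)/z}\psi\,d^nx$ at $p_i$ is
\begin{equation}\label{phase}
I_i(\psi)=\Delta_i^{-1/2}\Big\{\psi+z\Big[-\tfrac12F^{ab}\psi_{ab}+\tfrac12\ell^a\psi_a
+\big(\tfrac18Q-\tfrac18\ell^a\ell_a-\tfrac1{12}\Theta\big)\psi\Big]+O(z^2)\Big\}.
\end{equation}
It is well defined on $\HH$. It carries $\nabla_v$ to $v+v(u_i)/z$ and $\nabla_{z\pal_z}$ to $z\pal_z-u_i/z$.

A \emph{splitting} is a right inverse $\sigma:\RR\to\HH$ of the reduction map, linear over functions of $s$. For two splittings define $(\sigma:\sigma')\in\mathrm{End}\,\RR$ by $\sigma-\sigma'\equiv z\,(\sigma:\sigma')$ modulo $z^2\HH$. Let $e_i$ be the idempotents of $\RR$. On the Morse locus define numbers $R_i^\sigma$ and a one-form $\Omega_\sigma$ by
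\[
\Delta_i^{1/2}I_i(\sigma e_i)=1+zR_i^\sigma+O(z^2),\qquad
\Omega_\sigma=\sum_i\Big(R_i^\sigma\,du_i+\frac1{24}\,d\log\Delta_i\Big).
\]
Since $v(u_i)=v(F)(p_i)$, these forms satisfy
\begin{equation}\label{change}
\Omega_\sigma(v)-\Omega_{\sigma'}(v)=\tr\big(C_{v(F)}\,(\sigma:\sigma')\big).
\end{equation}
A primitive form gives the splitting $\sigma_\zeta:\bar\omega_\alpha\mapsto\omega_\alpha$. The next lemma is Givental's formula in this notation.

\begin{lemma}\label{givental}
$\Omega_{\sigma_\zeta}=2\,dG+\frac1{12}\,d\log\Nm\phi$.
\end{lemma}

\begin{proof}
Write the matrix $(I_i(\omega_\alpha))$ as $\mathbf R\Psi$, with $\mathbf R=1+zR+\cdots$. Then $R_i^{\sigma_\zeta}=R_{ii}$. With $U=\mathrm{diag}(u_i)$, the second equation in (\ref{flat}) reads $z\pal_z\mathbf R-z^{-1}[U,\mathbf R]=\mathbf RV$. The terms of order $z^0$ give $V=[R,U]$, and the diagonal terms of order $z$ give
\[
R_{ii}=\sum_jR_{ij}V_{ji}=\sum_{j\ne i}\frac{V_{ij}^2}{u_i-u_j}\,.
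\]
Now use (\ref{Gdef}) and $\eta_i=\phi(p_i)^2/\Delta_i$.
\end{proof}

\section{Residues and the $G$-function on the caustic}

Each term in $\Omega_\sigma$ is singular on the caustic. There is, however, one splitting for which their sum can be evaluated. Consider the B\'ezoutian
\[
B(x,x')=\det\int_0^1F_{ab}\big(x'+\lambda(x-x')\big)\,d\lambda\,,
\qquad \beta(\psi)(x)=\Res_{x'}\big[B(x,x')\psi(x')\big].
\]
If $x\neq x'$ are both critical, the integrated matrix annihilates $x-x'$, so $B(x,x')=0$. On the Morse locus $\beta(e_i)=B(x,p_i)/\Delta_i$ therefore reduces to $e_i$. By continuity $\beta$ is a splitting everywhere, as is classical \cite{SS}.

For small $y\in\C^n$ let $\Tr_y\psi$ be the sum of $\psi$ over the solutions of $F_a(x,s)=y_a$, counted with multiplicity. This is the residue of $\psi\det(F_{ab})$ with respect to the functions $F_a-y_a$, and it is holomorphic in $(y,s)$.

\begin{theorem}\label{residue}
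Let $v$ be a vector field on the parameter space and put $m=v(F)$. Then
\begin{equation}\label{bezout}
\Omega_\beta(v)=\Big[\frac1{12}\sum_a\frac{\pal}{\pal y_a}\Tr_y(m_a)
-\frac1{24}\sum_{a,b}\frac{\pal^2}{\pal y_a\pal y_b}\Tr_y(mF_{ab})\Big]_{y=0}.
\end{equation}
In particular every $\Omega_\sigma$ extends holomorphically over the caustic. For any isolated hypersurface singularity and any primitive form, at every point of $M$,
\[
dG(v)=\frac12\,\Omega_\beta(v)+\frac12\tr\big(C_m\,(\sigma_\zeta:\beta)\big)-\frac1{24}\,v(\log\Nm\phi)\,.
\]
\end{theorem}

\begin{proof}
Near a Morse point $p$ the function $\psi=B(p+x,p)/\Delta$ satisfies
\[
\log\psi=\tfrac12\ell_cx^c+\big(\tfrac16F^{ab}F_{abcd}-\tfrac18F^{ab}{}_{c}F_{abd}\big)x^cx^d+O(x^3).
\]
At $p$ this gives $\psi_c=\frac12\ell_c$ and $F^{cd}\psi_{cd}=\frac13Q-\frac14\Theta+\frac14\ell^c\ell_c$. On substitution into (\ref{phase}) the terms $\ell^c\ell_c$ cancel, leaving $R^\beta=\frac1{24}(\Theta-Q)$. The critical point moves with velocity $-F^{ab}m_b$, so $v(\log\Delta)=F^{ab}m_{ab}-\ell^am_a$. Hence $p$ contributes
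\begin{equation}\label{local}
\tfrac1{24}\big[F^{ab}m_{ab}-\ell^am_a-m(Q-\Theta)\big]
\end{equation}
to $\Omega_\beta(v)$.

Along the branch of solutions through $p$ one has $\pal/\pal y_a=F^{ab}\pal_b$. Therefore
\[
\frac{\pal m_a}{\pal y_a}=F^{ab}m_{ab}\,,\qquad
\frac{\pal^2(mF_{ab})}{\pal y_a\pal y_b}=\frac{\pal(m_a+m\ell_a)}{\pal y_a}
=F^{ab}m_{ab}+\ell^am_a+m(Q-\Theta).
\]
So $p$ also contributes (\ref{local}) to the right-hand side of (\ref{bezout}), and that side is holomorphic. The remaining statements follow from (\ref{change}) and Lemma \ref{givental}.
\end{proof}

This contains Hertling's extension theorem, and the proof needs no description of the multiplication on the caustic.

\section{The $G$-function for an arbitrary singularity}

To integrate $dG$, the germ will be placed inside a polynomial. Give the $x_a$ weights $0<w_a<1$, and let $\deg$ be the weighted degree. A \emph{model} of $f$ is a family $F=P+\sum_{j=1}^\mu s_j\theta_j$ of polynomials such that:
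\begin{itemize}
\item $P=P_\infty+(\text{terms of degree}<1)$, where $P_\infty$ is weighted homogeneous of degree $1$ with an isolated critical point, and $\deg\theta_j<1$;
\item the germ of $P$ at $0$ is right equivalent to $f$, and $F$ is a universal unfolding of this germ;
\item all other critical points of $P$ are Morse.
\end{itemize}

Every $f$ has a model. Take $k$ so large that $f$ is $k$-determined and its Jacobi ring has a basis of monomials $\theta_j$ of ordinary degree at most $k$. Put $P=j^kf+h+\sum x_a^{k+2}$, where $h$ is a form of degree $k+1$. For $x\ne0$ the map $h\mapsto dh(x)$ is onto, so Sard's theorem gives the last condition for generic $h$. Universal unfoldings of equivalent germs are isomorphic, so every primitive form of $f$ can be studied on a model.

Let $\HH^{\rm gl}$ be the lattice of $F$ on a ball containing all its critical points. It is the sum of the lattice $\HH$ of the germ at the origin and a rank one lattice for each other critical point $p$. It has two natural bases.
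\begin{itemize}
\item The first is a row $\chi=(\chi_1,\dots,\chi_r)$ of monomials forming a basis of the Jacobi ring of $P_\infty$.
\item The second, again called $\omega$, consists of the $\omega_\alpha\in\HH$ and the generators $\omega_p$ of the other summands, normalized by $I_p(\omega_p)=1$. It satisfies $z\nabla_v\omega=\omega C_v$, where $C_v$ is the matrix of multiplication by $v(F)$.
\end{itemize}
Denote the corresponding splittings by $\sigma_\chi$ and $\sigma_\omega$.

\begin{lemma}\label{vanish}
$\Omega_{\sigma_\chi}=0$.
\end{lemma}

\begin{proof}
Enlarge the family to all polynomials $P_\infty+(\text{terms of degree}<1)$. The row $\chi$ is still a basis, and by Theorem \ref{residue} the form $\Omega_{\sigma_\chi}$ is holomorphic on the whole vector space of coefficients. The action $F\mapsto\lambda F(\lambda^{-w}x)$ has positive weights on this space. It multiplies $u_i$ by $\lambda$, $R_i^{\sigma_\chi}$ by $\lambda^{-1}$, and $\Delta_i$ by a constant. So it preserves $\Omega_{\sigma_\chi}$. A holomorphic one-form invariant under an action with positive weights is zero.
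\end{proof}

Multiplication by $e^{(F-P)/z}$, expanded in powers of $s$, maps $\HH^{\rm gl}$ into $\HH^{\rm gl}|_{s=0}[z^{-1}][[s]]$ and carries $\nabla_v$ to $v$. Define the $r\times r$ matrix of formal oscillatory integrals $\II$ by
\[
e^{(F-P)/z}\,\chi=\omega|_{s=0}\;\II(z,s),\qquad \II=\sum_{k\in\mathbb Z}\II_k(s)z^k,
\]
and form the block Toeplitz matrix $T_N=(\II_{i-j})_{0\le i,j<N}$. The primitive form enters $T_N$ only through the basis $\omega_\alpha$ at the single point $s=0$. Let $\mm$ be the maximal ideal of $\C[[s]]$.

\begin{theorem}\label{toeplitz}
For any isolated hypersurface singularity, any primitive form, any model and any $N\geq1$,
\[
G\equiv-\frac12\log\det T_N-\frac1{24}\log\Nm\phi-\frac1{48}\sum_{p\neq0}\log\Delta_p
\pmod{\C+\mm^{N+1}}.
\]
Here $\Nm$ is taken in the rank $\mu$ Jacobi ring of the germ at the origin, and $\Delta_p(s)$ are the Hessians at the other critical points. Moreover
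$\phi\equiv\sum_{k=1}^r\chi_k\,(T_N^{-1})_{k1}\pmod{\mm^N}$.
\end{theorem}

\begin{proof}
The matrix $\II$ has two factorizations.

For the first, write $\chi=\omega g$ with $g=g_0+zg_1+\cdots$, and $e^{(F-P)/z}\omega=\omega|_{s=0}\,\SSS$. Then $z\,d\SSS=\SSS C$ and $\SSS|_{s=0}=1$. So $\SSS=1+O(z^{-1})$ and $\II=\SSS g$.

For the second, write $e^{(F-P)/z}\chi=\chi\TT$ in the lattice of $P$. Then $\II=A\TT$, where $A=g|_{s=0}$ contains no negative powers of $z$.

Fix $v=\pal/\pal s_j$. Then $v\II=\II\Gamma$, where $\Gamma=z^{-1}\Gamma_{-1}+\Gamma_0+\cdots$ is the connection matrix in the basis $\chi$, and $\Gamma_{-1}=g_0^{-1}C_vg_0$. By (\ref{change}) and Lemmas \ref{givental} and \ref{vanish},
\begin{equation}\label{target}
\tr(g_0^{-1}g_1\Gamma_{-1})=\Omega_{\sigma_\chi}(v)-\Omega_{\sigma_\omega}(v)
=-v\Big(2G+\frac1{12}\log\Nm\phi+\frac1{24}\sum_{p\ne0}\log\Delta_p\Big).
\end{equation}
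It must be shown that the left-hand side equals $v(\log\det T_N)$ modulo $\mm^N$.

Work in $\C^r((z))[[s]]$. Let $\Pi_-,\Pi,\Pi_+$ be the projections onto the powers $z^j$ with $j<0$, $0\le j<N$ and $j\geq N$ respectively. Thus $T_N$ is the operator $\Pi\II$ on the image of $\Pi$. Define the projections
\[
Y=T_N^{-1}\Pi\II,\qquad Y^0=(\Pi\TT\Pi)^{-1}\Pi\TT
\]
onto this image. Two filtrations will be used.

\emph{Degree.} Give $z^j$ times the $k$th basis vector the degree $j+\deg\chi_k$. Reducing a polynomial to the basis $\chi$ does not raise the degree when $\deg z=1$, and $(F-P)/z$ has negative degree. Hence $\Gamma$ and $\TT-1$ strictly lower the degree, and $Y^0$ does not raise it.

\emph{Order.} Give $z^js^\nu$ the order $j+|\nu|$. None of $\II,\TT,A^{\pm1}$ and the three projections $\Pi_-,\Pi,\Pi_+$ lowers the order. By expansion about $s=0$, neither does $Y$ or $Y^0$. In a vector of order at least $N$, the coefficient of $z^j$ lies in $\mm^{N-j}$.

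Taking traces on the image of $\Pi$,
\[
v(\log\det T_N)=\tr(Y\Gamma)=\tr(\Pi\Gamma)+\tr(Y\Pi_+\Gamma)+\tr(Y\Pi_-\Gamma).
\]
The first trace vanishes by degree.

For the second, let $\xi$ lie in the image of $\Pi_+$ and put $\xi'=\TT(\xi-Y^0\xi)$. This vector has order at least $N$ and $\Pi\xi'=0$. So
\[
Y\xi-Y^0\xi=T_N^{-1}\Pi A\,\Pi_-\xi'\equiv0\pmod{\mm^{N+1}}.
\]
Thus $Y$ may be replaced by $Y^0$, and the trace then vanishes by degree.

For the third, note that $\Pi_-\Gamma$ sends a polynomial in $z$ with constant term $b$ to $z^{-1}\Gamma_{-1}b$. Only the $z^0$ coefficient of $Y(z^{-1}b)$ is therefore needed, for vectors $b$ independent of $z$. Put
\[
\xi=z^{-1}g^{-1}g_0b=z^{-1}b-g_0^{-1}g_1b+O(z).
\]
Since $\II\xi=z^{-1}\SSS g_0b$ has only negative powers of $z$,
\[
0=Y\xi=Y(z^{-1}b)+\Pi\xi+Y\Pi_+\xi .
\]
The last term has order at least $N$. So the $z^0$ coefficient of $Y(z^{-1}b)$ is $g_0^{-1}g_1b$ modulo $\mm^N$. The third trace is thus the left-hand side of (\ref{target}) modulo $\mm^N$, and integration gives the formula for $G$.

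Finally take $\xi=g^{-1}b$. Then $\Pi\II\xi=b$, so $T_N^{-1}b=\Pi\xi+Y\Pi_+\xi$. The top left block of $T_N^{-1}$ is therefore $g_0^{-1}$ modulo $\mm^N$. Since $\bar\omega=\bar\chi g_0^{-1}$ and $\bar\omega_1=\phi$, the formula for $\phi$ follows.
\end{proof}

As $G$ is holomorphic, letting $N\to\infty$ determines it on the whole germ $M$.

\section{The $G$-function for weighted homogeneous singularities}

Now let $f$ be weighted homogeneous of degree $1$, with weights $0<w_a<1$, and put $d_a=1-w_a$. Take $F=f+\sum s_j\theta_j$ with weighted homogeneous $\theta_j$, and set $\deg s_j=1-\deg\theta_j$ and $\deg z=1$. Let $M_0$ be the marginal subspace, spanned by the directions of degree $0$. Let $M_{\geq0}$ be spanned by the directions of degree $\geq0$.

The operator $\nabla_{z\pal_z}+\nabla_E$ acts on $\HH$ as $\deg-\frac12\sum(1-2w_a)$. By (\ref{flat}), and since $\phi$ is a unit, any primitive form has degree $0$, and $\ch=\sum(1-2w_a)$. The $\omega_\alpha$ may be chosen homogeneous, of degrees $q_\alpha\in[0,\ch]$. Then $\VV=\mathrm{diag}(q_\alpha-\ch/2)$ and $E=\sum(1-q_\alpha)t^\alpha\pal_\alpha$.

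The constant $dG(E)$ is zero, because $E$ vanishes at the origin. This has two consequences. The first is Hertling's identity \cite{He1}
\begin{equation}\label{variance}
\tr\VV^2=\mu\ch/12\,.
\end{equation}
The second is that the restriction of $G$ to $M_{\geq0}$ depends only on the marginal variables.

On $M_0$ the leading term $\phi$ is a function of $s$ alone. Each $\omega_\alpha$ is represented there by a polynomial in $x$ of degree $q_\alpha$, since $z$ can be eliminated using $z\pal_a\psi=-F_a\psi$. The ring $\C[x]$ is free over $\C[F_1,\dots,F_n]$, and so the products
\[
F_1^{\nu_1}\cdots F_n^{\nu_n}\,\omega_\alpha\,,\qquad \sum_a\nu_ad_a+q_\alpha=k,
\]
form a basis of the polynomials of degree $k$. Let $\DD_k(s)$ be the determinant of this basis with respect to the monomials, normalized by $\DD_k(0)=1$. It depends only on the classes $\bar\omega_\alpha=\phi\,\pal F/\pal t^\alpha$ in $\RR$, because a change of representatives acts unipotently. Define $D_k$ by
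\[
\sum_k\lambda^k\log D_k=\prod_a(1-\lambda^{d_a})\sum_k\lambda^k\log\DD_k\,.
\]
For $k>\ch$ the Koszul complex of $F_1,\dots,F_n$ is exact in degree $k$, and has constant matrices in the bases above. In this range $D_k$ is therefore the normalized determinant of that complex in monomial bases. It is a rational function of the coefficients of $F$ and does not involve $\zeta$.

\begin{theorem}\label{weighted}
For $k>\ch$ the sequence $D_k$ is periodic, and every common multiple of the $d_a$ is a period. Let $p$ be any period and let $B_2(x)=x^2-x+\frac16$. For any primitive form the $G$-function on $M_{\geq0}$ is
\[
G=-\frac12\sum_{0\le k\le\ch}\Big(k-\frac{\ch}2\Big)\log D_k
+\sum_{\ch<k\le\ch+p}\Big[\frac p4B_2\Big(\frac{k-\ch/2}{p}\Big)-\frac{\ch}{48p}\Big]\log D_k
-\frac{\mu}{24}\log\phi\,.
\]
\end{theorem}

The proof compares derivatives along $M_0$. Fix a point of $M_0$, call the polynomial there $f$, and rescale $\zeta$ so that $\phi=1$ at this point. Let $\sigma:\RR\to\C[x]$ be the graded map sending $\bar\omega_\alpha$ to the polynomial representing $\omega_\alpha$. For a homogeneous polynomial $\psi$ write
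\[
\psi\,\sigma=\sigma C_\psi+\sum_af_a\kappa_a\,,\qquad
L^a_\psi=\overline{\kappa_a}\,,\qquad \Xi_\psi=-\sum_a\overline{\pal_a\kappa_a}\,,
\]
with $\kappa_a:\RR\to\C[x]$. The endomorphisms $L^a_\psi$ of $\RR$ are well defined because the $f_a$ form a regular sequence. The endomorphism $\Xi_\psi$ has degree $\deg\psi-1$, and is characterized by the identity $\psi\sigma=\sigma(C_\psi+z\Xi_\psi+O(z^2))$ in $\HH$. The definitions give
\begin{equation}\label{leibniz}
\begin{aligned}
L^a_{\psi\psi'}&=L^a_\psi C_{\psi'}+C_\psi L^a_{\psi'}\,,\\
\Xi_{\psi\psi'}&=\Xi_\psi C_{\psi'}+C_\psi\Xi_{\psi'}-\sum_aC_{\pal_a\psi}L^a_{\psi'}\,.
\end{aligned}
\end{equation}
Let $v$ be tangent to $M_0$, and put $m=v(F)$ and $K_a=L^a_{m_a}$. There is no summation convention in this section. The $z^0$ term of $\nabla_v\omega=z^{-1}\omega C_v$ says that
\begin{equation}\label{transport}
\overline{v(\omega_\alpha)}=-\Xi_m\bar\omega_\alpha\,,\qquad\text{and in particular}\qquad \Xi_me=-v(\log\phi)\,e\,.
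\end{equation}

\begin{lemma}\label{ordering}
For every weighted homogeneous polynomial $m$ of degree $1$,
\[
\sum_a\tr\Big[\Big(\VV-\frac{d_a}2\Big)C_{m_a}\Xi_{x_a}\Big]
=\tr(\VV\Xi_m)+\sum_a\tr\Big[\Big(\frac{\VV}2+\frac{1-2w_a}{12}\Big)K_a\Big].
\]
\end{lemma}

\begin{proof}
By linearity take $m=x_{a_1}\cdots x_{a_l}$, and abbreviate $C_{x_{a_j}}$ to $C_j$. By (\ref{leibniz}),
\[
\Xi_m=\sum_jC_1\cdots C_{j-1}\,\Xi_{x_{a_j}}C_{j+1}\cdots C_l
-\sum_{i<j}C_1\cdots\widehat{C_i}\cdots C_{j-1}\,L^{a_i}_{x_{a_j}}C_{j+1}\cdots C_l\,.
\]
In $\tr(\VV\Xi_m)$ move the factors $C_{j+1}\cdots C_l$ cyclically to the left. As $C_\psi\VV=(\VV-\deg\psi)C_\psi$, this subtracts their total degree from $\VV$. Then average over the $l!$ orderings of the factors. Two given factors occur in a given order with probability $\frac12$, and three with probability $\frac16$.

For $i\ne j$ put $r_{ij}=1-w_{a_i}-w_{a_j}$ and $Z_{ij}=C_{m/(x_{a_i}x_{a_j})}L^{a_i}_{x_{a_j}}$. The average is
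\[
\tr(\VV\Xi_m)=\sum_a\tr\big[(\VV-\tfrac12d_a)C_{m_a}\Xi_{x_a}\big]
-\sum_{i\ne j}\tr\big[(\tfrac12\VV-\tfrac16r_{ij})Z_{ij}\big].
\]
The same procedure applied to the first rule in (\ref{leibniz}) gives
\[
\sum_a\tr(\VV K_a)=\sum_{i\ne j}\tr\big[(\VV-\tfrac12r_{ij})Z_{ij}\big],\qquad
\tr K_a=\sum_{i:\,a_i=a}\ \sum_{j\ne i}\tr Z_{ij}\,.
\]
From $\Xi_{x_ax_b}=\Xi_{x_bx_a}$ one finds $L^a_{x_b}-L^b_{x_a}=[\Xi_{x_a},C_{x_b}]-[\Xi_{x_b},C_{x_a}]$. The trace of this against any $C_\psi$ is zero, so $\tr Z_{ij}=\tr Z_{ji}$. Hence $\sum r_{ij}\tr Z_{ij}=\sum_a(1-2w_a)\tr K_a$. The lemma now follows from $\frac12\VV-\frac16r_{ij}=\frac12(\VV-\frac12r_{ij})+\frac1{12}r_{ij}$.
\end{proof}

\begin{lemma}\label{marginal}
The derivative of $G$ along $v$ is given by
\[
2\,dG(v)=\tr(\VV\Xi_m)
+\sum_a\tr\Big[\Big(\frac{\VV^2}{2d_a}+\frac{\VV}2+\frac{d_a}{12}-\frac{\ch}{24d_a}\Big)K_a\Big]
-\frac{\mu}{12}\,v(\log\phi)\,.
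\]
\end{lemma}

\begin{proof}
Fix $a$. Let $v_1,v_2$ be the flat vector fields whose values at the chosen point are the classes of $x_a$ and $m_a$, and let $W_a=v_1(C_{v_2})=v_2(C_{v_1})$ at that point. On the flat plane $\tau_1v_1+\tau_2v_2$ through the point, $E=d_a\tau_1v_1+w_a\tau_2v_2$. The coefficient of $\tau_1\tau_2$ in the second identity of Theorem \ref{virasoro} is
\begin{equation}\label{fourpoint}
2w_ad_a\,dG(v_1\circ v_2)=\tr\Big[\Big(\frac{\ch}{24}-\frac{\VV^2}2-\frac{w_ad_a}{12}\Big)W_a\Big].
\end{equation}

To find $W_a$, induce the family $f+\tau_1x_a+\tau_2m_a$ from the universal unfolding and pull back the basis $\omega$. As in the proof of Theorem \ref{toeplitz}, the matrix of $e^{(\tau_1x_a+\tau_2m_a)/z}\sigma$ in the basis $\omega|_{\tau=0}$ factorizes as $\SSS g$. Here $\SSS=1+\SSS_1/z+\cdots$ with $d\SSS_1=C$, and $g$ is regular in $z$ and equals $1$ at $\tau=0$. To first order in $\tau$,
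\[
\SSS=1+z^{-1}(\tau_1C_{x_a}+\tau_2C_{m_a}),\qquad g_0=1+\tau_1\Xi_{x_a}+\tau_2\Xi_{m_a}\,.
\]
Comparing the coefficients of $\tau_1\tau_2z^{-1}$ and using (\ref{leibniz}) gives
\[
\pal_{\tau_1}\pal_{\tau_2}\SSS_1
=\Xi_{x_am_a}-C_{x_a}\Xi_{m_a}-C_{m_a}\Xi_{x_a}=[\Xi_{x_a},C_{m_a}]-K_a\,.
\]
The flat coordinates, centred at the chosen point, are $t=\SSS_1e$. The vectors $\Xi_{x_a}e$ and $\Xi_{m_a}e$ have negative degree and so vanish. Thus $\pal_{\tau_1}\pal_{\tau_2}t=\Xi_{x_am_a}e$, which has degree $0$ and equals $c_ae$ for some number $c_a$. By the chain rule,
\[
W_a=[\Xi_{x_a},C_{m_a}]-K_a-c_a\,.
\]

Euler's identity $m=\sum w_ax_am_a$ and (\ref{transport}) give $\sum w_ac_a=-v(\log\phi)$. Also
\[
\tr\big(\VV^2[\Xi_{x_a},C_{m_a}]\big)=-2d_a\tr\big[(\VV-\tfrac12d_a)C_{m_a}\Xi_{x_a}\big].
\]
Divide (\ref{fourpoint}) by $d_a$, sum over $a$ and use (\ref{variance}). The result is
\[
2\,dG(v)=\sum_a\tr\Big[\Big(\VV-\frac{d_a}2\Big)C_{m_a}\Xi_{x_a}
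+\Big(\frac{\VV^2}{2d_a}-\frac{\ch}{24d_a}+\frac{w_a}{12}\Big)K_a\Big]-\frac\mu{12}v(\log\phi).
\]
Lemma \ref{ordering} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
Differentiate the basis $F^\nu\omega_\alpha$ along $v$. By (\ref{transport}), the diagonal block belonging to the multi-index $\nu$ is $-\Xi_m+\sum_a\nu_aK_a$. Summing the traces over $\nu$ gives, for $\epsilon>0$,
\begin{equation}\label{generating}
\sum_ke^{-\epsilon(k-\ch/2)}\,v(\log D_k)
=\tr\Big[e^{-\epsilon\VV}\Big(-\Xi_m+\sum_a\frac{K_a}{e^{\epsilon d_a}-1}\Big)\Big].
\end{equation}
All $q_\alpha$ are at most $\ch$, so this proves the periodicity for $k>\ch$.

Multiply (\ref{generating}) by $1-\ch\epsilon^2/24$ and take the coefficient of $\epsilon$ in the Laurent expansion at $\epsilon=0$. On the right use
\[
\frac{e^{-\epsilon\VV}}{e^{\epsilon d_a}-1}=\frac1{\epsilon d_a}-\Big(\frac{\VV}{d_a}+\frac12\Big)
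+\epsilon\Big(\frac{\VV^2}{2d_a}+\frac{\VV}2+\frac{d_a}{12}\Big)+\cdots .
\]
By Lemma \ref{marginal} the coefficient is $v(2G+\frac\mu{12}\log\phi)$. On the left sum the periodic tail using
\[
\frac{e^{-\epsilon x}}{1-e^{-\epsilon p}}=\frac1{\epsilon p}+\Big(\frac12-\frac xp\Big)+\frac{\epsilon p}2B_2\Big(\frac xp\Big)+\cdots .
\]
The coefficient is then the derivative of twice the two sums in the theorem. Since the point of $M_0$ and the vector $v$ were arbitrary, the theorem follows.
\end{proof}

Suppose that $f$ is a form of ordinary degree $h$, and put $\rho=n(h-2)$. By Cayley's theorem \cite[Chapter 13]{GKZ}, for every $k>\ch$ in $\frac1h\mathbb Z$ the determinant $D_k$ is a constant multiple of the resultant $\Disc$ of $F_1,\dots,F_n$. One may then take $p=1/h$.

\begin{corollary}\label{forms}
For a form of degree $h$ in $n$ variables with an isolated critical point, on $M_{\geq0}$,
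\[
G=-\frac1{4h}\sum_{j=0}^{\rho}(2j-\rho)\log D_{j/h}
+\frac{3\rho^2+6\rho+2-h\rho}{48h}\log\Disc-\frac{(h-1)^n}{24}\log\phi\,.
\]
\end{corollary}

\section{Simple and simple elliptic singularities}

\begin{example}
Take $F=x_1^3+x_2^3+x_3^3+s\,x_1x_2x_3$, and put
\[
\delta=1+\tfrac1{27}s^3,\qquad \varpi={}_2F_1\big(\tfrac13,\tfrac13;\tfrac23;-\tfrac1{27}s^3\big).
\]
The flat coordinates of \cite{NY}, as recorded in \cite{St}, have $\phi=1/\varpi$ and $ds/dt=\delta\varpi^2$. The classes $\bar\omega_\alpha$ are
\[
\varpi^{-1},\qquad \delta^{1/3}x_a\,,\qquad \delta^{2/3}x_ax_b\ \ (a<b),\qquad \delta\varpi\,x_1x_2x_3\,.
\]
Hence $D_0=\varpi^{-1}$, $D_{1/3}=\delta$, $D_{2/3}=\delta^2$ and $D_1=\delta^3\varpi$, while $\Disc$ is proportional to $\delta^3$. Corollary \ref{forms} gives
\[
G=-\frac1{12}\log(\varpi^6\delta^{10})+\frac{19}{24}\log\delta+\frac13\log\varpi
=-\frac1{24}\log\frac{(ds/dt)^2}{\delta}\,,
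\]
in agreement with Strachan's formula for $\widetilde E_6$.
\end{example}

In all three simple elliptic cases \cite{St} gives $e^{-24G}=s'(t)^{a}\,\delta(s)^{-b}$. Here $\delta$ is a polynomial, $a=2,\frac32,1$ respectively, and $s(t)$ is automorphic for a non-elementary Fuchsian group.

It follows that $dG/dt$ is not a rational function of $t$. Otherwise the connection on the canonical bundle of $\mathbb P^1$ for which $\delta^{-b/a}ds$ is horizontal would be meromorphic on $\mathbb P^1$ and invariant under the group. It would have a pole, because the bundle has non-zero degree. Its poles would then form a finite non-empty invariant set, which is impossible for a non-elementary group.

\begin{corollary}\label{converse}
For any isolated hypersurface singularity and any primitive form, $G$ is constant if and only if the singularity is simple.
\end{corollary}

\begin{proof}
For a simple singularity $M=M_{\geq0}$ and $M_0$ is a point, so $G$ is constant.

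Every other singularity is adjacent to a simple elliptic one \cite[\S15]{AGV}. So there is a point of $M$, arbitrarily near the origin, at which $F$ has a simple elliptic critical point of generic modulus. Near this point $M$ is the product of the bases of universal unfoldings of the individual critical points, and $\HH$ is the sum of their lattices. Choose a primitive form on each factor, using that of \cite{St} on the elliptic one. This gives a basis $\omega^0$, a leading term $\phi^0$, and the sum $G^0$ of the $G$-functions of the factors. Write $\omega=\omega^0g$ with $g=g_0+zg_1+\cdots$. By (\ref{change}) and Lemma \ref{givental},
\begin{equation}\label{compare}
2\,d(G-G^0)=\tr(C^0g_1g_0^{-1})-\tfrac1{12}\,d\log\Nm(\phi/\phi^0),
\end{equation}
where $C^0$ is the multiplication written in the basis $\bar\omega^0$.

Restrict to the line on which only the marginal flat coordinate $t$ of the elliptic factor varies, with $t=0$ at the chosen point. For degree reasons $Z=C^0(\pal_t)$ is constant and $Z^2=0$. Parallel transport of the two bases gives
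\[
(1+tZ/z)\,g(z,t)=g(z,0)\,\SSS,\qquad \SSS=1+O(z^{-1}).
\]
The left-hand side has at most a simple pole in $z$, so $\SSS=1+\SSS_1/z$ and
\[
g(z,t)=(1-tZ/z)\,g(z,0)\,(1+\SSS_1/z).
\]
The coefficient of $z^{-1}$ must vanish, which gives $(g_0(0)-tZg_1(0))\,\SSS_1=tZg_0(0)$. Therefore $\SSS_1$, $g_0$ and $g_1$ are rational in $t$.

The function $\Nm(\phi/\phi^0)$ is a polynomial in the first column of $g_0$. Its coefficients are constant along the line: on the elliptic factor only the component along the unit contributes, and the other factors do not move. So the right-hand side of (\ref{compare}) is rational in $t$. Since $dG^0/dt$ is not rational, $dG/dt$ cannot vanish identically.
\end{proof}

\section{Discussion}

The three formulae have different ranges. Theorem \ref{residue} holds for every singularity and involves only the germ, but it describes $dG$. Theorem \ref{toeplitz} describes $G$ in the same generality, at the cost of an auxiliary polynomial and a limit, although each Taylor coefficient is exact at a finite stage. Theorem \ref{weighted} is finite and needs no auxiliary polynomial. No finite formula for $G$ is claimed in the directions of negative degree, or for germs that are not weighted homogeneous.

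Combined with the construction in \cite{DZ1}, these results give the first order deformation of the hierarchy of any isolated hypersurface singularity. Corollary \ref{converse} shows that the $G$-function term in the genus one free energy is absent only in types $A$, $D$ and $E$. Two questions are left open. One is the extension to boundary singularities, whose $G$-functions can have logarithmic singularities on the caustic. The other is whether the B\'ezoutian splitting also turns the higher genus graph sums of \cite{Gi2} into residues that are regular term by term.

\end{document}
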